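# An exact solution of hyperbolic JT gravity on the disk at finite cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We regularize the sum over metrics of curvature −1 on the disk by immersed polygons with geodesic and horocyclic sides. We prove that the joint measure of boundary length and area has a continuum limit, and we compute it in closed form. This gives the disk partition function at every boundary length and cosmological constant. Its density of states is nonnegative, and it tends to the Schwarzian partition function as the cosmological constant tends to −∞. The proof carries Budd's row-by-row decomposition of flat disks to the hyperbolic plane, and analyses the resulting nonlocal Riccati equation by scattering theory.

## 1. Introduction

### The problem and previous results

The disk partition function of negatively curved Jackiw–Teitelboim (JT) gravity is the formal integral of $e^{b\,\mathrm{Area}}$ over metrics of curvature −1 on the disk with a given boundary length. The *pressure* $b$ is a negative multiple of the cosmological constant. When length and pressure both tend to infinity, one expects the Schwarzian theory. Its partition function was computed by Stanford and Witten [SW], and rigorously by Bauerschmidt, Losev and Wildemann [BLW]. The *finite cutoff* problem is to define and evaluate the integral without taking this limit.

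- Kitaev and Suh [KS] and Yang [Y] solved the variant in which the boundary is a Brownian loop. Such a loop need not bound a disk.
- Stanford and Yang [SY] restricted the sum to embedded disks and obtained approximations at large pressure. Other definitions use canonical quantization or the $T\bar T$ deformation [IKTV, GPRST].
- Ferrari [F1, F2] observed that the sum over metrics is a sum over all *immersed* disks. He predicted that it has a continuum limit for every cosmological constant, predicted its exponents, and argued that the Schwarzian theory emerges at large pressure. He suggested that an exact solution might exist "at least in the flat case". Chaudhuri and Ferrari [CF] computed it to one loop with matter of central charge $c\to-\infty$.
- For immersed *flat* disks without area weight there are rigorous results. Budd [B] enumerated rectilinear disks, and Ang [A] identified their conformal scaling limit.

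To my knowledge, neither the existence nor the value of the limit was known for immersed hyperbolic disks, in any regularization. We establish both for the following one.

### The model

Write $\mathbb H^2$ as $\mathbb R^2$ with metric $dy^2+e^{-2y}dx^2$. Vertical lines are geodesics and horizontal lines are horocycles. A *box* is a coordinate rectangle. If it has height $h$ and top length $l$, then its bottom has length $e^hl$ and its area is $(e^h-1)l$.

A *slit polygon* is a disk immersed in $\mathbb H^2$, with vertical and horizontal sides and one marked horizontal side, the *base*. Each corner either has angle $\pi/2$, or has angle $2\pi$ and joins two vertical sides. The disk may overlap itself. We identify polygons under orientation-preserving isometries that preserve the upward direction.

Following [B], we cut along the horizontal rays issuing from the reflex corners. A generic slit polygon falls into boxes that form a binary tree. This gives the following coordinates, which can be taken as the definition of the model.

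Take a plane binary tree with a root edge and $n\ge1$ leaves. Give each of its $2n-1$ edges a height $h_e>0$, and each leaf a signed length $\xi_i\in\mathbb R$. Put $\Phi_h(x)=xe^{h\,\mathrm{sgn}\,x}$ and define recursively
$$x_e=\begin{cases}\xi_i& \text{if $e$ ends at leaf } i,\\ X_{e'}+X_{e''}&\text{if $e$ has children } e',e'',\end{cases}\qquad X_e=\Phi_{h_e}(x_e).$$
The edge $e$ carries a box of height $h_e$ with horizontal sides $|x_e|$ and $|X_e|$. The latter faces the root, and is the bottom if $X_e>0$ and the top otherwise. At each inner vertex, glue the two shorter horizontal sides next to each other onto the longest, in the planar order. This always glues tops to bottoms.

The box of $e$ has area $X_e-x_e$. Write $X$ for the value of $X_e$ at the root edge, and $S=\sum\xi_i$. The area and perimeter of the polygon are
$$A=X-S,\qquad \ell=2\sum h_e+\sum|\xi_i|+|X|.$$
For a large parameter $a$, the inverse mesh size, define
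$$M_a=\sum_{n\ge1}\ \sum_{\text{trees}}\frac a2\Big(\frac{a^3}{2}\Big)^n e^{-a\ell}\prod_e dh_e\prod_i d\xi_i .$$
This is Lebesgue measure on polygons, with a perimeter weight and the critical weight per side. The renormalized boundary length and area are
$$\beta=\frac n{a^2},\qquad \alpha=A-2b_a\beta,\qquad\text{where } b_a=\frac1\pi\log\frac{4a}{e}.$$

### Results

**Theorem 1.** *Fix $q\in\mathbb R$ and put $b=b_a+q$. Let $\varphi(\beta,\alpha)$ be bounded and continuous, and vanish for $\beta$ outside a compact subset of $(0,\infty)$. Then*
$$\lim_{a\to\infty}\int\varphi(\beta,\alpha)\,e^{bA-b^2\beta}\,dM_a=\iint\varphi(\beta,\alpha)\,e^{q\alpha-q^2\beta}Z(\beta,\alpha)\,d\alpha\,d\beta,$$
*where*
$$\boxed{Z(\beta,\alpha)=\frac1{4\beta^2}\exp\Big(-\frac{\alpha^2}{4\beta}-\frac{\pi\alpha}\beta-\beta e^{-\pi\alpha/\beta}\Big).}$$
*In particular, the partition function at length $\beta$ and renormalized pressure $q$ is*
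$$Z_q(\beta):=\int_{\mathbb R} e^{q\alpha-q^2\beta}Z(\beta,\alpha)\,d\alpha=\frac1{2\beta}\int_{\mathbb R}e^{2\pi(s-q)}\exp\Big(-\beta\big(s^2+e^{2\pi(s-q)}\big)\Big)ds. \tag{1}$$

The last equality is the substitution $s=q-\alpha/(2\beta)$.

**Corollary 2.** *The function $Z_q(\beta)$ is finite for all $q\in\mathbb R$ and $\beta>0$, and has the following properties.*

1. *(Schwarzian limit.) With $Z_{\rm Sch}(\beta)=\frac{\sqrt\pi}2\beta^{-3/2}e^{\pi^2/\beta}$,*
$$1-\beta e^{3\pi^2/\beta-2\pi q}\le \frac{e^{2\pi q}Z_q(\beta)}{Z_{\rm Sch}(\beta)}\le1 .$$
2. *(Density of states.) We have $Z_q(\beta)=\int_0^\infty e^{-\beta E}\mathcal N_q(E)\,dE$, where*
$$\mathcal N_q(E)=\frac1{4\pi}\mathrm{Leb}\Big\{x>0:\ x+\Big(q+\frac{\log x}{2\pi}\Big)^2\le E\Big\}.$$
*As $q\to\infty$, $e^{2\pi q}\mathcal N_q(E)\to\sinh(2\pi\sqrt E)/(2\pi)$.*
3. *(Short boundaries.) As $\beta\to0$, $Z_q(\beta)\sim1/(4\pi\beta^2)$, and the law of $G=\pi\alpha/\beta-\log\beta$ given $\beta$ tends to the standard Gumbel law.*

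*Proof.* For 1, use $1-t\le e^{-t}\le1$ with $t=\beta e^{2\pi(s-q)}$ in (1). For 2, substitute $x=e^{2\pi(s-q)}$ and use Fubini's theorem. In the variable $s$, the set defining $\mathcal N_q$ increases to $(-\sqrt E,\sqrt E)$ as $q\to\infty$. For 3, apply dominated convergence to
$$e^{q\alpha-q^2\beta}Z(\beta,\alpha)\,d\alpha=\frac{e^{-G-e^{-G}}}{4\pi\beta^2}\exp\Big(-\beta\Big(q-\frac{G+\log\beta}{2\pi}\Big)^2\Big)dG.\qquad\square$$

Removing the boundary mark divides by $\beta$, so part 3 gives the exponent −3 predicted in [F1].

Theorem 1 concerns length and area in this regularization. We do not prove convergence of the surfaces themselves, or that other regularizations have the same limit.

### Method

Removing the first row, as in [B], gives a quadratic equation for the measure of the base length. We use signed lengths as in [ADS], and treat the area weight as an imaginary magnetic field as in [KS, Y]. In Fourier space we get a nonlocal Riccati equation for a function $f$.

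The main new observation is that the two Miura transforms [M] of $f$ extend holomorphically to opposite half-planes. This determines the modulus of a Jost function in the limit, without knowledge of $f$. A trace formula in the style of [ZF] then gives the partition function.

## 2. The row equation

Let $L=\log a$, $1\le z\le a$ and $|b|\le a/2$. Consider the probability density
$$\gamma(\xi)=\frac{a^2-b^2}{2a}e^{-a|\xi|-b\xi},\qquad \chi(k):=\int e^{ik\xi}\gamma(\xi)\,d\xi=\frac{a^2-b^2}{a^2-b^2+P},\quad P=k^2+2ibk.$$
Let $\langle\cdot\rangle$ denote summation over trees and integration against $\prod e^{-2ah_e}dh_e\prod(a^2-z)\gamma(\xi_i)d\xi_i$. The trees with $n$ leaves have mass
$$2a\,\mathrm{Cat}_{n-1}4^{-n}(1-z/a^2)^n\le Can^{-3/2}e^{-nz/a^2},\tag{2}$$
and the total mass is $a-\sqrt z$.

Let $w=w_z$ be the image of this measure under $X$. It decreases with $z$. Since $A=X-S$,
$$F(z):=\int\gamma(-x)\,w(dx)=\int\Big(1-\frac z{a^2}\Big)^n\Big(1-\frac{b^2}{a^2}\Big)^{n+1}e^{bA}\,dM_a.\tag{3}$$

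Removing the root box gives
$$w=\mathcal R\big((a^2-z)\gamma+w*w\big),\qquad \mathcal R=\int_0^\infty e^{-2ah}(\Phi_h)_*\,dh.\tag{4}$$
For $x>0$ the convolution equals $\int_0^xw(y)w(x-y)dy+2\int_0^\infty w(x+y)w(-y)dy$. These terms correspond to the steps **G** and **L**, **R** of [B].

The semigroup $(\Phi_h)_*$ has norm $e^{h/2}$ on $L^2(\mathbb R)$. Thus $u\mapsto\mathcal R(w*u)$ is a strict contraction both on finite measures and on $L^2$, and iterating (4) shows that $w$ has a density in $L^2$. Moreover $\mathcal R=(2a-\mathcal G)^{-1}$, where the generator $\mathcal G$ satisfies $\mathrm{Re}(\mathcal Gu,u)\le\frac12\|u\|_2^2$. By (4), $w$ lies in the domain of $\mathcal G$.

**Lemma 3.** *There is an absolute constant $C_0\ge1$ such that $\int|x|\,w(dx)\le C_0(L+|b|/\sqrt z)$ for large $a$.*

*Proof.* The density $\gamma$ has mean $O(|b|/a^2)$ and variance $O(a^{-2})$. By (2),
$$\langle|S|\rangle\le C\sum_n an^{-3/2}e^{-nz/a^2}\Big(\frac{\sqrt n}a+\frac{n|b|}{a^2}\Big)\le C\Big(L+\frac{|b|}{\sqrt z}\Big).$$
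Let $h$ be the height of the root box and $A'$ the area outside it. The root edge has $x_e=S+A'$, so $A\le e^hA'+(e^h-1)|S|$. Integrating gives
$$(2a-1)\langle A\rangle\le2(a-\sqrt z)\langle A\rangle+\langle|S|\rangle .$$
This also holds with $\langle A\rangle$ restricted to trees of bounded size, where it is finite. Hence $\langle A\rangle\le\langle|S|\rangle$. Finally, $|X|\le|S|+A$. ∎

**Conventions.** Put
$$K=8C_0,\qquad z_0=K^2,\qquad N=a^{1/10},\qquad \rho=a/2.$$
From now on $|b|\le KL$, $z$ lies in a fixed compact subset of $[z_0,\infty)$, and $a$ is large. All estimates are uniform in these parameters. We write $D=k\,\frac d{dk}$ and $\nabla^2u(z)=u(z)-2u(z+1)+u(z+2)$.

For a finite measure $u$, let $\hat u_\pm(k)=\int_{\pm x>0}e^{ikx}u(dx)$, defined for $\pm\mathrm{Im}\,k\ge0$. Set $p_\pm=\hat w_\pm$, and $f=a-p_+-p_-$ on $\mathbb R$. Then
$$f(0)=\sqrt z,\qquad \mathrm{Re}f\ge\sqrt z,\qquad |Dp_\pm|\le C_0\big(L+|b|/\sqrt z\big)|k|.\tag{5}$$
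Since $\partial_h\Phi_h=|\Phi_h|$, the Fourier transform of $\mathcal Gw$ is $Dp_+-Dp_-$. So (4) becomes
$$\boxed{f^2+Dp_+-Dp_-=U,\qquad U:=a^2-(a^2-z)\chi.}\tag{6}$$

Let $\omega(t)=t/\sqrt{1+t^2}$ and $\Omega(k)=a\,\omega(k/a)$. For complex $|k|\le\rho$,
$$U-z=\frac{(a^2-z)P}{a^2-b^2+P}=\Omega^2+\frac{2ibk}{(1+k^2/a^2)^2}+O(L^2|k|/a).\tag{7}$$
For all real $k$ we have $U=\Omega^2+O(1+L|k|)$. By (5) and (6), the same holds for $f^2$. Dividing $f^2-\Omega^2$ by $f+|\Omega|$, whose real part is at least $1+|\Omega|$, gives
$$f=|\Omega|+O\big(L(1+|k|/a)\big),\qquad k\in\mathbb R.\tag{8}$$

## 3. Regularity in the base length

**Lemma 4.** *Let $v=w_z-w_{z'}$ with $z\le z'\le z+1$. Then $\|v\|_2=O(L)$. On the rays $k=re^{\pm i\pi/4}$,*
$$|D\hat v_\pm|+|D^2\hat v_\pm|\le CL\min(r,r^{-1/2}).$$

*Proof.* Subtracting two copies of (6) gives
$$(f_z+f_{z'})\hat v-\widehat{\mathcal Gv}=(z'-z)\chi .$$
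Pair this with $\hat v$ in $L^2$ and take real parts. As $\mathrm{Re}f_{z'}\ge\frac12$, we get $\int\mathrm{Re}f_z\,|\hat v|^2\le\int|\chi||\hat v|$. By Cauchy–Schwarz, $\int|\hat v|^2\le\int|\chi|^2/\mathrm{Re}f_z$.

By (5) and (8), $1/\mathrm{Re}f_z\le CL(1+|k|/a)/(1+|\Omega|)$. Also $|\chi|\le C/(1+k^2/a^2)$. The last integral is therefore $O(L^2)$.

On the rays, $|e^{ikx}|=e^{-r|x|/\sqrt2}$ for $\pm x>0$. The bound $CLr$ follows from Lemma 3, and the bound $CLr^{-1/2}$ from Cauchy–Schwarz. ∎

Put $\sigma=\nabla^2w$ and $\Theta=\nabla^2F(z)$. Our aim is to compute the limit of $\Theta$.

**Lemma 5.** *We have $\Theta=O(L^2)$. For $\kappa=re^{\pm i\pi/4}$ with $r>0$,*
$$\kappa\,\hat\sigma_\pm(\kappa)=\pm i\Theta+O\big(L^2r^{-1/2}+Lra^{-1/2}\big).$$

*Proof.* Let $r\ge1$. By Plancherel's theorem,
$$2\pi\big(\mp i\kappa\hat\sigma_\pm(\kappa)-\Theta\big)=\int_{\mathbb R}\hat\sigma\Big(\frac\kappa{\kappa-k}-\chi\Big)dk=\int\hat\sigma\,\frac{(1-\chi)\kappa}{\kappa-k}\,dk+\int2|\Omega|\hat\sigma\,T\,dk,$$
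where $T=\chi k/(2|\Omega|(\kappa-k))$. We have $|\kappa-k|\asymp r+|k|$, $|1-\chi|\le C\min(1,|k|/a)$ and $\|\sigma\|_2=O(L)$. So the first integral on the right is $O(Lra^{-1/2})$.

For the second, note that
$$|T|+|DT|\le C(r+|k|)^{-1}(1+|k|/a)^{-1}\qquad(k\ne0).$$
Put $v_j=w_{z+j}-w_{z+j+1}$. Applying $\nabla^2$ to (6), and using $\nabla^2U=0$, gives
$$2|\Omega|\hat\sigma=D(\hat\sigma_+-\hat\sigma_-)+(\hat v_0^2+\hat v_1^2)+2(|\Omega|-f_{z+1})\hat\sigma .$$
Integrate against $T$. In the first term, integrate by parts; there are no boundary terms, since $kT$ vanishes at $0$ and at infinity. By Lemma 4 and (8), the three terms contribute $O(Lr^{-1/2})$, $O(L^2/r)$ and $O(L^2r^{-1/2})$.

This proves the estimate for $r\ge1$. Since $\sigma$ has total variation $O(1)$, the case $r=1$ gives $\Theta=O(L^2)$. The case $r<1$ is then immediate. ∎

## 4. The Jost function

For $\nu\in\mathbb C$, let $y_\pm$ solve the following system on $0<k\le\rho$:
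$$Dy_+=fy_+-y_-,\qquad Dy_-=-fy_-+(z-\nu^2)y_+,\qquad y_+(\rho)=1,\quad y_-(\rho)=2\Omega(\rho).\tag{9}$$
Then $D^2y_\pm=(f^2\pm Df-z+\nu^2)y_\pm$. By (6), this reads
$$D^2y_\pm=(\nu^2+V_\pm)y_\pm,\qquad V_\pm=U-z\mp2Dp_\pm.\tag{10}$$
The potential $V_\pm$ is continuous on the quarter-disk $\{|k|\le\rho,\ 0\le\pm\arg k\le\pi/2\}$ and holomorphic inside. So $y_\pm$ extends to this quarter-disk, minus the origin, as a solution of (10).

Let $\Gamma_\pm$ be the segment from $\rho$ to $\pm i\rho$, and let $k_\pm$ be its midpoint. Define
$$C_\pm=\mp\,\mathrm{Im}\big(\overline{y_\pm}\,Dy_\pm\big)(\pm i\rho).$$

**Lemma 6.** *For $|\nu|\le N$ the following hold.*

(a) *On $\Gamma_\pm$, $y_\pm\ne0$ and $Dy_\pm/y_\pm=-\Omega+O(L)$. In particular $C_\pm>0$.*

(b) *Changing $(z,\nu)$ multiplies $C_\pm$, and $y_\pm(k)$ for $k\in\Gamma_\pm$, by $1+O(N^2/a)$.*

(c) *$C_-/C_+=e^{2\pi(b_a-b)+o(1)}$.*

*Proof.* (a) By (7) and (10), the function $\eta=Dy_\pm/y_\pm+\Omega$ satisfies
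$$D\eta=2\Omega\eta-\eta^2+D\Omega+Y_\pm+O(N^2),\qquad Y_\pm=\frac{2ibk}{(1+k^2/a^2)^2}\mp2Dp_\pm=O(aL).\tag{11}$$
By (8) and (9), $\eta(\rho)=O(L)$. Parametrize $\Gamma_\pm$ linearly by $\tau\in[0,1]$. Then
$$\mathrm{Re}\Big(\frac\Omega k\frac{dk}{d\tau}\Big)=\mathrm{Re}\frac{\rho(\pm i-1)}{\sqrt{1+k^2/a^2}}\le-ca .$$
Hence $d|\eta|/d\tau\le-ca|\eta|+C|\eta|^2+CaL$, and $\eta$ stays $O(L)$. This proves (a), and gives $C_\pm=|y_\pm(\pm i\rho)|^2(|\Omega(i\rho)|+O(L))$.

(b) Divide (11) by $2\Omega$ and integrate. Integration by parts gives $\int d\eta/\Omega=O(L/a)$, so
$$\log\frac{y_\pm(k)}{y_\pm(\rho)}=-\int_\rho^k\Big(\Omega+\frac{D\Omega+Y_\pm}{2\Omega}\Big)\frac{dk}k+O(N^2/a).\tag{12}$$
The integral does not depend on $\nu$. Changing $z$ changes $p_\pm$ by $O(1)$ uniformly, and hence changes $\int dp_\pm/\Omega$ by $O(1/a)$, again by parts. This proves (b).

(c) The paths $\Gamma_\pm$ are conjugate, so the terms in (12) involving only $\Omega$ cancel in $C_-/C_+$. The terms containing $b$ explicitly give
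$$\Big(\int_{\Gamma_+}-\int_{\Gamma_-}\Big)2ib\,(1+k^2/a^2)^{-3/2}\frac{dk}k=-2\pi b.$$
Therefore
$$\log\frac{C_-}{C_+}=2\log(2\Omega(\rho))-2\pi b-2\,\mathrm{Re}\sum_\pm\int_{\Gamma_\pm}\frac{dp_\pm}\Omega+o(1).\tag{13}$$

By (8), $\hat w(at)/a\to1-|\omega(t)|$. By Lévy's theorem, the image of $w/a$ under $x\mapsto ax$ converges weakly to a symmetric probability law. This law has no atoms, since its characteristic function vanishes at infinity. So $p_\pm(at)/a\to\psi(\pm t)$ locally uniformly on the closed half-planes, where $\psi$ is the transform of its restriction to $(0,\infty)$.

For $0<\tau<1$,
$$\psi(i\tau)=\frac1{2\pi}\int_{\mathbb R}\frac{\tau(1-|\omega(t)|)}{\tau^2+t^2}dt=\frac12-\frac{\tau}{\pi\sqrt{1-\tau^2}}\log\frac{1+\sqrt{1-\tau^2}}\tau .$$
Thus $\psi=\frac12+\frac i\pi\omega H$, where $H(t)=\log\frac{1+\sqrt{1+t^2}}{-it}$. Integration by parts lets us pass to the limit in (13):
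$$\log\frac{C_-}{C_+}=2\log a-2\pi b+I(\tfrac12)+o(1),\qquad I(\delta):=2\log(2\omega(\delta))-4\,\mathrm{Re}\int_\delta^{i\delta}\frac{d\psi}\omega .$$
On the positive real axis $\mathrm{Re}\,\psi=(1-\omega)/2$. On the imaginary axis $d\psi/\omega$ is imaginary. Hence $I'=0$.

Now let $\delta\to0$ and integrate $d\psi/\omega=\frac i\pi(dH+H\,d\log\omega)$ along the circular arc. This gives
$$I(\delta)=2\log(2\delta)+2\big(\log(2/\delta)-1\big)+o(1).$$
So $I=2\log(4/e)$, which proves (c). ∎

Since $V_\pm=O(|k|)$ at the origin, (10) has a solution $j_\pm=k^\nu u_\pm$ for $\mathrm{Re}\,\nu>-\frac12$, obtained by iterating the Volterra equation
$$u_\pm(k)=1+\int_0^1\frac{1-t^{2\nu}}{2\nu}V_\pm(tk)\,u_\pm(tk)\frac{dt}t .$$
It is holomorphic in $\nu$. For fixed $a$, both $u_\pm-1$ and $Du_\pm$ are $O(|k|)$. The Wronskians
$$J_\pm(\nu)=y_\pm Dj_\pm-j_\pm Dy_\pm$$
do not depend on $k$ and are holomorphic in $\nu$. They are jointly continuous in $(\nu,z,b)$, by (5), dominated convergence and the continuity of $w$ in total variation. We call $J:=J_-$ the Jost function.

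**Lemma 7.** *We have $J=(\nu+\sqrt z)J_+$. For $\nu=is$ with $s$ real,*
$$|J(is)|^2=\frac{2se^{\pi s}}{\sinh2\pi s}\Big(C_+(z+s^2)+C_-e^{-2\pi s}\Big).\tag{14}$$

*Proof.* Let $s\ne0$. As $k\to0$ we have $y_\pm=c_\pm k^{-\nu}+d_\pm k^\nu+o(1)$, with the corresponding expansion for $Dy_\pm$. Thus $J_\pm=2\nu c_\pm$. The first equation of (9) gives
$$c_-=(\sqrt z+\nu)c_+,\qquad d_-=(\sqrt z-\nu)d_+ .$$
The first claim follows by analytic continuation.

On the imaginary $k$-axis, $\nu^2+V_\pm$ is real, so $\mathrm{Im}(\overline{y_\pm}Dy_\pm)$ is constant there. Letting $k\to0$ along this axis gives
$$C_+=s\big(|c_+|^2e^{\pi s}-|d_+|^2e^{-\pi s}\big),\qquad \frac{C_-}{z+s^2}=s\big(|d_+|^2e^{\pi s}-|c_+|^2e^{-\pi s}\big).$$
Eliminate $|d_+|^2$ and use $|J|^2=4s^2(z+s^2)|c_+|^2$ to get (14). The case $s=0$ follows by continuity. ∎

## 5. The Jost function on a large arc

**Lemma 8.** *Uniformly for $|\nu|=N$ and $\mathrm{Re}\,\nu\ge0$, we have $J(\nu)\ne0$ and*
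$$\nabla^2\log J(\nu)=-\frac{\hat\sigma_-(0)}\nu-\frac{i\Theta}{\nu^2}+o(N^{-2}),$$
*where the logarithm is continuous in $z$.*

*Proof.* Choose the sign so that $\pm\mathrm{Im}\,\nu\ge0$. We work on the ray $k=re^{\pm i\pi/4}$ from $0$ to $k_\pm$, where $D=r\,d/dr$. Put
$$\lambda=N+r,\qquad m=\frac{N+r^2}\lambda\ge\frac12,\qquad Q=\sqrt{\nu^2+\Omega^2},\quad Q(0)=\nu .$$
Here $\pm\arg\nu^2\in[0,\pi]$, $|\Omega|\asymp r$, and $\pm\arg\Omega^2\in[\frac\pi2-\frac18,\frac\pi2]$. Hence $Q$ stays in the quadrant of $\nu$, and
$$|Q|\asymp\lambda,\qquad \mathrm{Re}\,Q\ge cr^2/\lambda,\qquad|DQ|+|D^2Q|\le Cr^2/\lambda .$$

*Step 1: a comparison principle.* Let $B$ be a nonzero combination, with nonnegative coefficients, of
$$B_1=\frac r\lambda,\qquad B_2=\frac{r^{1/4}}{N+r^{3/2}} .$$
There is an absolute $\varepsilon>0$ with $DB/B+2\,\mathrm{Re}\,Q\ge2\varepsilon m$. Indeed, $DB_1/B_1=N/\lambda$. Also $DB_2/B_2\ge\frac18$ unless $r^{3/2}\ge N/11$, and in that case $DB_2/B_2\ge-\frac54$ while $r^2/\lambda\ge cN^{1/3}$.

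Suppose that $D\zeta+\theta\zeta=\Xi$, and that $\zeta\to0$ and $\theta-2Q=O(r)$ as $r\to0$ for fixed $a$. Then, on any initial segment of the ray,
$$|\theta-2Q|\le\varepsilon m\ \text{ and }\ |\Xi|\le mB\quad\Longrightarrow\quad|\zeta|\le B/\varepsilon .\tag{15}$$
This holds because $(|\zeta|-B/\varepsilon)\exp\int_1^r\mathrm{Re}\,\theta\,\frac{dr}r$ is nonincreasing and tends to $0$ as $r\to0$.

*Step 2: the logarithmic derivative.* Let $R=Dj_\pm/j_\pm$ and $\eta=R-Q$. Then
$$D\eta+2Q\eta+\eta^2=V_\pm-\Omega^2-DQ=:2Q\eta_1 .$$
By (5), (7) and Cauchy's estimate, $|\eta_1|+|D\eta_1|\le CLB_1$. The function $\zeta=\eta-\eta_1$ satisfies
$$D\zeta+(2Q+\eta)\zeta=-D\eta_1-\eta\eta_1 .$$
The bound $|\eta|\le\varepsilon m$ holds near $r=0$. As long as it holds, (15) gives $|\eta|\le CLB_1\le CLN^{-1/2}m$, which is less than $\varepsilon m/2$. By continuity, $j_\pm\neq0$ on the whole ray and
$$R=Q+O(Lr/\lambda).\tag{16}$$
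Evaluate $J_\pm=j_\pm y_\pm(R-Dy_\pm/y_\pm)$ at $k_\pm$. By (16) and Lemma 6(a), the last factor is $2\Omega(k_\pm)+O(L)$. Thus $J_\pm\ne0$.

*Step 3: dependence on $z$.* Take $z'$ and $v$ as in Lemma 4. Put $\Delta=R_z-R_{z'}$ and $\theta=R_z+R_{z'}$. Then
$$D\Delta+\theta\Delta=W+W_0,\qquad W=\mp2D\hat v_\pm,\qquad W_0=(z'-z)(1-\chi)=O(r/a).\tag{17}$$
The function $\zeta=\Delta-W/(2Q)$ satisfies
$$D\zeta+\theta\zeta=W_0-D\frac W{2Q}-(\theta-2Q)\frac W{2Q}.$$
By Lemma 4 and (16), the last two terms are $O(Lr^{1/4}/\lambda)=O(LmB_2)$. Also $W_0=O((N/a)mB_1)$, and $W/Q=O(LB_2)$. So (15) gives
$$|\Delta|\le C\big(LB_2+(N/a)B_1\big).$$

Divide (17) by $2Q$, integrate against $dr/r$, and integrate the term $D\Delta$ by parts. Using (16), we get
$$\int\Delta\frac{dr}r=\int\frac W{2Q}\frac{dr}r+O\Big(\frac La+L\int\frac{|\Delta|}{\lambda^2}\,dr\Big).$$
Since $N+r^{3/2}\ge N^{1/3}r$, the error is $O(L/a+L^2N^{-25/12})=o(N^{-2})$.

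The left side is a logarithm of $j_\pm(k_\pm;z)/j_\pm(k_\pm;z')$. By Lemma 6(b) and Step 2, the other two factors of $J_\pm$ change by a factor $1+O(N^2/a)$. Therefore
$$\log\frac{J_\pm(\nu;z)}{J_\pm(\nu;z')}=\mp\int_0^{k_\pm}\frac{d\hat v_\pm}Q+o(N^{-2}).$$
The right side is $O(L/N)$ for all $z'\in[z,z+1]$, so this is the continuous branch of the logarithm.

*Step 4: the second difference.* Subtracting two such identities and integrating by parts gives
$$\nabla^2\log J_\pm=\pm\frac{\hat\sigma_\pm(0)}\nu\mp\int_0^{k_\pm}\hat\sigma_\pm\frac{\Omega\,d\Omega}{Q^3}+o(N^{-2}).$$
By Lemma 5,
$$\Omega\hat\sigma_\pm=\pm i\Theta+O\big(L^2r^{-1/2}+Lra^{-1/2}+L^2r^2/a^2\big).$$
The error contributes $O(L^2N^{-5/2}+La^{-1/2}N^{-1}+L^3a^{-2})=o(N^{-2})$ to the integral. Also
$$\int_0^{k_\pm}\frac{d\Omega}{Q^3}=\frac{\Omega}{\nu^2Q}\Big|_{k_\pm}=\frac1{\nu^2}+O(a^{-2}).$$
Hence $\nabla^2\log J_\pm=\pm\hat\sigma_\pm(0)/\nu-i\Theta/\nu^2+o(N^{-2})$.

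For the sign $-$, this is the claim. For the sign $+$, add
$$\nabla^2\log(\nu+\sqrt z)=\frac{\nabla^2\sqrt z}\nu+O(N^{-3}),$$
which holds because $\nabla^2z=0$. Then use $\hat\sigma_+(0)+\hat\sigma_-(0)=-\nabla^2\sqrt z$. ∎

## 6. Absence of zeros

**Lemma 9.** *The function $J$ has no zeros in the half-disk $\{|\nu|\le N,\ \mathrm{Re}\,\nu\ge0\}$.*

*Proof.* There are none on the arc, by Lemma 8. There are none on the imaginary segment, by (14) and $C_\pm>0$. At a zero with $\mathrm{Re}\,\nu>0$, both $J_+$ and $J_-$ vanish. Then $y_\pm$ is a multiple of $j_\pm$, so $y_\pm$ and $Dy_\pm$ tend to $0$ as $k\to0$.

Suppose first that $\nu>0$, and put $E=z-\nu^2<z$. By (9),
$$D\big(|y_-|^2-|E||y_+|^2\big)=-2\,\mathrm{Re}f\,\big(|y_-|^2+|E||y_+|^2\big)+2(E+|E|)\,\mathrm{Re}(\overline{y_-}y_+).$$
This is nonpositive, because $\mathrm{Re}f\ge\sqrt z$. The differentiated quantity is positive at $k=\rho$, so it cannot tend to $0$ as $k\to0$. Thus there are no zeros on $(0,N]$.

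So for every $b\in[-KL,KL]$, $J$ has no zeros on the boundary of either quarter of the half-disk. By the argument principle, the number of zeros in each quarter does not depend on $b$.

For the quarter $\pm\mathrm{Im}\,\nu>0$, take $b=\pm KL$. On the ray from $0$ to $k_\pm$, the exact formula in (7) gives
$$\pm\mathrm{Im}\,U\ge\pm\tfrac12\mathrm{Im}\,P\ge|b|r/\sqrt2 .$$
By (5) and the choice of $K$ and $z_0$, we have $|2Dp_\pm|\le|b|r/2$. Hence $\pm\mathrm{Im}(\nu^2+V_\pm)>0$ on the ray. At a zero of $J$ we would get
$$\pm\mathrm{Im}(\overline{y_\pm}Dy_\pm)(k_\pm)=\pm\int\mathrm{Im}(\nu^2+V_\pm)\,|y_\pm|^2\frac{dr}r>0 .$$
By Lemma 6(a), the left side is negative. This is a contradiction. ∎

## 7. Proof of Theorem 1

Take $b=b_a+q$, which satisfies $|b|\le KL$ for large $a$, and put $g=e^{-2\pi q}$. By Lemma 9, $\nabla^2\log J$ is holomorphic near the closed half-disk. So $\nu\,\nabla^2\log J$ has the same integral from $-iN$ to $iN$ along the arc as along the diameter.

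By Lemma 8, the integral along the arc is $-2iN\hat\sigma_-(0)+\pi\Theta+o(1)$. Both $\hat\sigma_-(0)$ and $\Theta$ are real. Taking real parts gives the trace formula
$$\pi\Theta=-\int_{-N}^Ns\,\nabla^2\log|J(is)|\,ds+o(1).$$

By (14) and Lemma 6, there are numbers $g_a\to g$, independent of $s$ and $z$, such that
$$2\nabla^2\log|J(is)|=\nabla^2\log\big(z+s^2+g_ae^{-2\pi s}\big)+O(N^2/a).$$
The error contributes $O(N^4/a)=o(1)$, and the main term is $O((1+s^2)^{-2})$. Put $\mathcal E(s)=s^2+ge^{2\pi s}$. Dominated convergence and the change $s\to-s$ give
$$\lim_{a\to\infty}\Theta=\frac1{2\pi}\int_{\mathbb R}s\,\nabla^2\log\big(z+\mathcal E(s)\big)\,ds .$$

Now use the identities
$$\nabla^2\log(z+\mathcal E)=-\int_0^\infty e^{-\beta(z+\mathcal E)}(1-e^{-\beta})^2\frac{d\beta}\beta,\qquad -\int_{\mathbb R} se^{-\beta\mathcal E}ds=\pi g\int_{\mathbb R} e^{2\pi s}e^{-\beta\mathcal E}ds .$$
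The second holds because $\int\mathcal E'e^{-\beta\mathcal E}ds=0$. By Fubini's theorem and (1), for every $z\ge z_0$ and $q\in\mathbb R$,
$$\lim_{a\to\infty}\nabla^2F(z)=\int_0^\infty e^{-\beta z}(1-e^{-\beta})^2Z_q(\beta)\,d\beta=:\Lambda(z,q).\tag{18}$$

It remains to invert the Laplace transform. Define
$$\Lambda_a(z,q)=\int\Big(1-\frac1n\Big)(1-e^{-\beta})^2e^{-z\beta}\,e^{bA-b^2\beta}\,dM_a .$$
In (3) we have
$$\nabla^2\Big(1-\frac z{a^2}\Big)^n=\beta^2\Big(1-\frac1n\Big)\int_0^1\!\!\int_0^1\Big(1-\frac{z+t+t'}{a^2}\Big)^{n-2}dt\,dt' .$$
Use $e^{-x-x^2}\le1-x\le e^{-x}$ for small $x\geq0$, together with $b^4/a^2\to0$. For each fixed $\epsilon>0$, this gives
$$(1-o(1))\,\Lambda_a(z+\epsilon,q)\le\nabla^2F(z)\le(1+o(1))\,\Lambda_a(z,q).$$
Since $\Lambda$ is continuous, (18) implies $\Lambda_a(z,q)\to\Lambda(z,q)$ for all $z>z_0$ and all $q$.

Finally,
$$bA-b^2\beta=(b_aA-b_a^2\beta)+q\alpha-q^2\beta .$$
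So $\Lambda_a(z,q)$ is the moment generating function, at the point $(-z-q^2,q)$, of a positive measure in $(\beta,\alpha)$ that does not depend on $z$ or $q$. These points fill an open set.

By the continuity theorem for moment generating functions, for each $z>z_0$ and $q$, the image in $(\beta,\alpha)$ of the measure defining $\Lambda_a(z,q)$ converges weakly to
$$(1-e^{-\beta})^2e^{-z\beta}e^{q\alpha-q^2\beta}Z(\beta,\alpha)\,d\alpha\,d\beta .$$
Apply this to the bounded continuous function $\varphi\,e^{z\beta}(1-e^{-\beta})^{-2}$. On its support, $1-1/n\to1$ uniformly. Theorem 1 follows. ∎
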